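\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ve}{\varepsilon}
\newcommand{\op}{\operatorname}
\newcommand{\Tm}{T_{\min}}
\newcommand{\Ord}{\op{Ord}}
\newcommand{\dep}{\op{depth}}
\newcommand{\dist}{\op{dist}}
\newcommand{\HFK}{\widehat{HFK}}

\title{Knot Floer torsion and the shortest closed Reeb orbit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every contact form on a closed 3-manifold has a closed Reeb orbit, but the shortest period cannot be bounded in terms of the contact volume. In this paper, we bound it in terms of energy. We prove that on a closed Riemannian 3-manifold, every contact form has a closed Reeb orbit whose period is at most a constant times the $W^{1,3/2}$ norm of the form. The constant does not depend on the form or on the contact structure. On the 3-sphere we obtain a systolic inequality for all contact forms, with the volume replaced by the asymptotic crossing number. We construct fibered knots which fill the manifold along the Reeb flow, show that the absence of short orbits forces long torsion in their knot Floer homology, and bound this torsion using planar separators.
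\end{abstract}

\tableofcontents

\section{Introduction}

Taubes proved the Weinstein conjecture in dimension three: every Reeb flow on a closed 3-manifold has a closed orbit \cite{T}. It is natural to ask how long the shortest one can be. For convex energy levels in $\R^4$, and for geodesic flows on the 2-sphere, its period is at most a constant times the square root of the contact volume \cite{V,Cr}. Abbondandolo, Bramham, Hryniewicz, and Salom\~ao showed that no such bound holds for general contact forms, whatever the contact structure \cite{ABHS1,ABHS3}. Another approach is to fix a knotted Reeb orbit and filter embedded contact homology (ECH) by linking with it. This was introduced by Hutchings \cite{HuMAC} and carried out for the torus knots $T(2,q)$ by Nelson and Weiler \cite{NW}. Its dynamical applications bound the period of an orbit divided by its linking number with the knot.

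In this paper we bound the period itself, with no hypothesis on the contact form. In place of a fixed knot we use a sequence of knots which equidistribute. Linking with these knots approximates action, so the first jump in their knot filtrations detects a shortest orbit. We then estimate this jump by knot theory.

\subsection{Overview of systoles and crossing numbers}

Let $Y$ be a closed connected 3-manifold with a smooth contact form $\lambda$, contact structure $\xi=\ker\lambda$, and Reeb vector field $R$. We write $\Tm(\lambda)$ for the infimum of the periods $\int_\gamma\lambda$ of the closed Reeb orbits $\gamma$. It is attained whenever a closed orbit exists.

The known upper bounds for $\Tm$ which apply beyond special classes of flows involve auxiliary contact geometry. If $\lambda=f\lambda_0$, monotonicity of ECH spectral invariants gives $\Tm(\lambda)\le C(\lambda_0)\max f$, cf.~\cite{qech}. The constant depends on the plane field $\xi$. For overtwisted forms, Hofer's method \cite{Ho} gives a bound in terms of an overtwisted disk. The estimates in \cite{T} use a metric adapted to $\lambda$, which degenerates as $\lambda\wedge d\lambda$ becomes small. We know of no earlier bound by a norm of $\lambda$ which is uniform over all contact forms.

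Now let $Y=S^3=\R^3\cup\{\infty\}$. A closed 2-form $\omega$ corresponds to a divergence-free vector field $B$ on $\R^3$. Following Freedman and He \cite{FH}, set
\[
\op{cr}_0(\omega)=\frac1{4\pi}\iint\frac{|\det(B(x),B(y),x-y)|}{|x-y|^3}\,dx\,dy,
\qquad
\op{cr}(\omega)=\inf_{\Phi\in\op{Diff}(S^3)}\op{cr}_0(\Phi^*\omega).
\]
We call $\op{cr}(\omega)$ the \emph{asymptotic crossing number}. Without the absolute value, the integral is Arnold's helicity \cite{A}, which for $\omega=d\lambda$ is the contact volume up to sign. Together with the sharp Hardy-Littlewood-Sobolev inequality \cite{Li}, this gives, as in \cite{FH},
\begin{equation}\label{eq:FH}
\Big|\int_{S^3}\lambda\wedge d\lambda\Big|\ \le\ \op{cr}(d\lambda)\ \le\ (\pi/16)^{1/3}\,\|d\lambda\|_{L^{3/2}}^2 .
\end{equation}
The norm is taken in the round metric and is conformally invariant.

\subsection{Main results, organization, and future directions}

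Our first result is a quantitative form of the Weinstein conjecture.

\begin{theorem}\label{thm:main}
Let $Y$ be a closed connected oriented Riemannian 3-manifold. There is a constant $C$, depending only on $Y$ and its metric, such that every contact form $\lambda$ on $Y$ satisfies
\[
\Tm(\lambda)\le C\Big(\|d\lambda\|_{L^{3/2}}+\inf_{f\in C^\infty(Y)}\|\lambda-df\|_{L^1}\Big).
\]
If $b_1(Y)=0$, the second term can be omitted.
\end{theorem}

On the 3-sphere we can give a bound which involves no metric. It shows that the systolic inequality becomes true once crossings are counted without signs.

\begin{theorem}\label{thm:sphere}
Every contact form $\lambda$ on $S^3$, tight or overtwisted, satisfies
\[
\Tm(\lambda)\ \le\ 62\sqrt{\op{cr}(d\lambda)}\ \le\ 48\,\|d\lambda\|_{L^{3/2}} .
\]
\end{theorem}

\begin{remark}[The exponent]
The exponent $3/2$ cannot be lowered. Pulling back by a conformal dilation of $S^3$ does not change $\Tm$, but it makes $\|d\lambda\|_{L^p}$ arbitrarily small when $1\le p<3/2$. We have not tried to optimize the constants.
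\end{remark}

These theorems have two consequences in hydrodynamics. The first is a lower bound on magnetic energy under relaxation, which remains effective when Arnold's bound by helicity \cite{A} does not, as in the examples of \cite{ABHS1}. The second is a quantitative version of the existence of closed field lines for Beltrami fields, cf.~\cite{EG}.

\begin{corollary}\label{cor:fluid}
\begin{enumerate}
\item[(i)] If $\lambda$ is a contact form on the unit sphere $S^3$, then $\|\Phi^*d\lambda\|_{L^2}\ge\Tm(\lambda)/80$ for every diffeomorphism $\Phi$.
\item[(ii)] Let $u$ be a nowhere vanishing vector field on $Y$ with $\op{curl}u=\kappa u$, where $\kappa\neq0$ is constant. Then $u$ has a closed field line $\gamma$ with $\int_\gamma|u|\,ds\le C|\kappa|\,\|u\|_{L^{3/2}}$, where $C$ depends only on $Y$ and its metric.
\end{enumerate}
\end{corollary}

Behind these results is the following statement about knots. Here $\Ord(K)$ is the knot Floer torsion order \cite{AE,JMZ}, $\op{br}(K)$ is the bridge index, and $c(K)$ is the crossing number. Admissible monodromies are defined in \S\ref{ss:gap}; they are area preserving and standard near the boundary.

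\begin{theorem}\label{thm:knot}
Every knot $K\subset S^3$ satisfies $\Ord(K)\le62\sqrt{c(K)}$. If $K$ is fibered, then every admissible monodromy of $K$ has an interior periodic point of period at most $\Ord(K)+1\le\op{br}(K)$.
\end{theorem}

\begin{remark}[Comparison with knot filtered ECH]
The period of a periodic point is the linking number of its orbit with $K$. For $T(2,q)$, Theorem \ref{thm:knot} gives an orbit with linking number at most 2. This is the level at which the generator of grading 2 enters the knot filtration computed in \cite{NW}. More generally, the periodic monodromy of $T(p,q)$ has least period $\min\{p,q\}=\op{br}(T(p,q))$, so the bound is sharp for torus knots. The inequality $\Ord(K)+1\le\op{br}(K)$ is due to Juh\'asz, Miller, and Zemke \cite{JMZ}.
\end{remark}

We now outline the proof.

\subsubsection*{Periodic points and torsion}
Suppose that a monodromy has no periodic points of period less than $w$. By a theorem of Colin, Ghiggini, and Honda \cite{CGH}, the knot Floer homology of the binding then has a gap of width $w$ below its top two generators. In \S\ref{s:floer} we show that such a gap forces an invariant, which we call the depth, to be at least $w-1$. In $S^3$ the depth is the torsion order. The relation between gaps and torsion is known for L-space knots \cite{JMZ}.

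\subsubsection*{Torsion and crossing numbers}
A band move changes the torsion order by at most one, and the torsion order of a connected sum is the maximum of those of its summands \cite{JMZ}. In \S\ref{s:crossing} we combine these facts with the planar separator theorem \cite{LT}. The recursion follows the pattern used by Balacheff and Sabourau to construct short sweepouts of surfaces \cite{BS}.

\subsubsection*{From contact forms to open books}
In \S\ref{s:openbook} we construct, for arbitrarily large $N$, a fibered knot which approximates $N\,d\lambda$ as a current. Its monodromy has no periodic points of period much below $N\,\Tm(\lambda)$. We use the approximation of volume preserving maps by cyclic permutations, due to Lax and Alpern \cite{Lax,Al}. Open books related to a contact form have been constructed by other methods, for example in \cite{Gi,CDHR}. Here we need a connected binding, together with control of both its geometry and the return time. In \S\ref{s:proofs} we compare the two estimates and let $N\to\infty$.

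\begin{remark}[Future directions]
Abbondandolo, Bramham, Hryniewicz, and Salom\~ao asked whether $\Tm^2$ is bounded by a multiple of the volume for dynamically convex forms on $S^3$ \cite{ABHS2}. We do not answer this question. By Theorem \ref{thm:sphere}, a positive answer would follow if the first inequality in \eqref{eq:FH} could be reversed, up to a constant, for such forms.
\end{remark}

\section{From periodic points to torsion}\label{s:floer}

In this section we define the depth of a knot, describe its behavior under band moves, and bound it from below using the monodromy. All Floer homology is taken over $\F=\Z/2$.

\subsection{The depth of a knot}

Let $K$ be an oriented null-homologous knot in a closed oriented 3-manifold $Y$, with Seifert surface $S$. Let $\mathcal C$ be its knot Floer complex over $\F[U,V]$, summed over all spin-c structures \cite{OSk,Z1}. The relative homology class of $S$ determines an integer Alexander grading $A$. The differential preserves $A$, and $A(U)=-1$, $A(V)=1$. We use the following standard facts.
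\begin{enumerate}
\item[(F1)] Setting $U=V=0$ computes $\HFK(Y,K)$. Setting $U=1$ gives $CF^-(Y)$, with variable $V$. Setting $U=1$ and $V=0$ gives $\widehat{CF}(Y)$.
\item[(F2)] Up to homotopy, $\mathcal C$ is unchanged by exchanging $U$ and $V$ and negating $A$. Reversing the orientation of $Y$ dualizes $\mathcal C$.
\item[(F3)] Connected sum corresponds to tensor product.
\item[(F4)] If $\mathfrak s$ is a torsion spin-c structure, then $HF^\infty(Y,\mathfrak s)\ne0$, and hence $\widehat{HF}(Y,\mathfrak s)\ne0$. This follows from the computation with twisted coefficients in \cite[Thm.~10.12]{OSp} and Nakayama's lemma.
\end{enumerate}

The graded complex $\mathcal C/V$ is homotopy equivalent to a finite direct sum of copies of $\F[U]$ and of two-term complexes $\F[U]\xrightarrow{U^k}\F[U]$ with $k\ge1$. This gives a homogeneous basis of $\HFK(Y,K)$. Some basis elements are \emph{unmatched}. The others are \emph{matched} in pairs, whose gradings differ by the corresponding $k$. By (F1), the number of unmatched elements is $\dim\widehat{HF}(Y)$.

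\begin{definition}
The \emph{torsion order} $\Ord(K)$ is the largest $k$ which occurs, or zero if there is none. The \emph{spread} is the largest difference between the gradings of two unmatched elements. We define $\dep(K,S)$ to be the larger of the torsion order and the spread.
\end{definition}

In $S^3$ the spread is zero. By (F2), the depth is unchanged if we use $\mathcal C/U$ in place of $\mathcal C/V$, or if we reverse the orientation of $Y$. By (F3),
\begin{equation}\label{eq:sum}
\Ord(K_1\#K_2)=\max\{\Ord(K_1),\Ord(K_2)\}.
\end{equation}
Also by (F3), if $J$ and its Seifert surface lie in a ball in $Y$, then the spread of $J$ is zero, and its torsion order is that of the corresponding knot in $S^3$.

\subsection{Band moves}

All band moves are oriented. If $K'$ is obtained from $K$ by band moves, then adding the bands to $S$ gives a 2-chain with boundary $K'$. We call its relative homology class the \emph{induced class}. For $Y=S^3$, the next lemma is contained in \cite[Thm.~1.2]{JMZ}, and we follow the proof given there.

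\begin{lemma}\label{lem:band}
If the knot $K'$ is obtained from the knot $K$ by $b$ band moves, and $S'$ lies in the induced class, then $\dep(K,S)\le\dep(K',S')+b$.
\end{lemma}

\begin{proof}
Let $M$ and $M'$ be the homologies of $\mathcal C/V$ for the two knots. The bands define a connected cobordism in $[0,1]\times Y$. Decorate it so that the region corresponding to $V$ is a thin strip running from $K$ to $K'$. The link Floer TQFT \cite{Z1} assigns $\F[U]$-linear maps $F:M\to M'$ and $G:M'\to M$ to this cobordism and its reverse.

Either composite cobordism is a product with $b$ tubes attached, with all feet in the region corresponding to $U$. Attaching such a tube multiplies the cobordism map by $U$. This is a local relation, valid in any ambient cobordism; see \cite[Lem.~5.3]{JZ} and \cite[Lem.~3.1, Prop.~4.1]{JMZ}. Thus $GF=U^b$ and $FG=U^b$.

If $t\in M$ is torsion, then $U^{\Ord(K')}F(t)=0$. Applying $G$ shows that $\Ord(K)\le\Ord(K')+b$.

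The closed surface formed from the cobordism, $S$, and $S'$ is null-homologous. By the grading formula of \cite{Z2}, the maps $F$ and $G$ therefore have Alexander degrees $d$ and $d'$ which do not depend on the spin-c structure. Necessarily $d+d'=-b$. Both maps are injective modulo torsion.

Let $a_+$ and $a_-$ be the largest and smallest gradings of unmatched elements for $K$, and define $a'_\pm$ likewise. Then $a_+$ is the largest grading in which $M/\op{Tors}$ is nonzero, and $a_-$ is the largest grading in which it has dimension $\dim\widehat{HF}(Y)$. Injectivity gives $a'_+\ge a_++d$ and $a_-\ge a'_-+d'$. Hence $a_+-a_-\le a'_+-a'_-+b$.
\end{proof}

\subsection{Gaps in knot Floer homology}\label{ss:gap}

Suppose now that $K$ is fibered, with fiber $S$ of genus $g$. Following \cite[\S2.4]{CGH}, we consider representatives $\phi$ of the monodromy for which there is a 1-form $\sigma$ on $S$ with the following properties.
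\begin{itemize}
\item $d\sigma$ is an area form, and $\phi^*\sigma-\sigma$ is exact.
\item $\sigma=e^\rho d\vartheta$ in collar coordinates $(\rho,\vartheta)$, where $\partial S=\{\rho=0\}$ and $\rho<0$ in the interior.
\item $\phi$ fixes $\partial S$ pointwise, with derivative $\left(\begin{smallmatrix}1&0\\a&1\end{smallmatrix}\right)$ for some $a<0$.
\end{itemize}
We call such a $\phi$ \emph{admissible}. The last condition says that points near $\partial S$ drift slowly in the positive $\vartheta$ direction.

\begin{theorem}[{\cite[Cor.~1.9, \S2.4]{CGH}}]\label{thm:CGH}
Let $\phi$ be admissible, with all interior periodic points nondegenerate. Then $\HFK(-Y,-K,d-g)$ is the homology of a complex generated by the orbit sets of total period $d$. These are formed from the interior periodic orbits of $\phi$ and one boundary orbit $h$ of period one, where $h$ and the hyperbolic orbits have multiplicity at most one.
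\end{theorem}

\begin{proposition}\label{prop:gap}
If an admissible monodromy of $K$ has no interior periodic point of period less than $w$, then $\dep(K,S)\ge w-1$.
\end{proposition}

\begin{proof}
We may assume $w\ge2$. Make the interior periodic points nondegenerate by an exact perturbation which is small in the Whitney topology of the interior of $S$. This creates no periodic point of period less than $w$. The only orbit sets of period less than $w$ are then $\emptyset$ and $h$. By Theorem \ref{thm:CGH} and (F2), the group $\HFK(Y,K)$ has one generator $x$ in grading $g$, one generator $y$ in grading $g-1$, and no others in gradings above $g-w$.

The terms of the differential which are linear in $U$ or $V$ induce maps $d_U$ and $d_V$ on $\HFK(Y,K)$, of degrees $1$ and $-1$. The coefficient of $UV$ in $\partial^2=0$ shows that these maps commute. Since $d_Ux=0$, we get $d_Ud_Vx=0$. Thus $d_Uy=0$ or $d_Vx=0$. By (F2), reversing the orientation of $Y$ exchanges these alternatives, so we may assume $d_Uy=0$.

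Suppose that $\dep(K,S)\le w-2$. Since $d_Uy=0$, the elements $x$ and $y$ are not matched with each other. Every other basis element lies at least $w-1$ gradings below both. So $x$ and $y$ are unmatched, by the bound on the torsion order. There are no other unmatched elements, by the bound on the spread. Hence $\widehat{HF}(Y)$ has basis $[x],[y]$. For $Y=S^3$ this is already a contradiction.

In general there are two cases. Suppose first that $d_Vx=0$. The same argument shows that the unmatched elements for $\mathcal C/U$ have gradings $g$ and $g-1$. By (F2) they have gradings $-g$ and $1-g$. This is impossible, because $g$ is an integer.

Suppose instead that $d_Vx=y$. Then $x$ and $y$ belong to the same spin-c structure $\mathfrak s$. It is the only one with $\widehat{HF}(Y,\mathfrak s)\neq0$, so it is torsion by (F4). Use a reduced model of $\mathcal C$ in this spin-c structure. The only generators in gradings at least $g-1$ are $x$ and $y$, and they have Maslov gradings of opposite parity. Therefore $\partial x=Vy$ modulo $V^2$. Setting $U=1$, the spectral sequence from $\widehat{HF}(Y,\mathfrak s)\otimes\F[V,V^{-1}]$ to $HF^\infty(Y,\mathfrak s)$ has first differential $[x]\mapsto V[y]$. Thus $HF^\infty(Y,\mathfrak s)=0$, contradicting (F4).
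\end{proof}

\section{Torsion and crossing numbers}\label{s:crossing}

In this section we bound the depth from above, first for knots in $S^3$ and then in a general 3-manifold.

\subsection{Knots in the 3-sphere}

\begin{lemma}\label{lem:fuse}
Let $\mathcal L$ be a link in a ball, with $k$ components. Suppose that it is a split union of links which each have a diagram with at most $n$ crossings. Then $k-1$ band moves in the ball turn $\mathcal L$ into a connected sum of knots, each with crossing number at most $n$.
\end{lemma}

\begin{proof}
The oriented smoothing of a crossing between different components is a band move which joins them. When no such crossings remain, the link is a split union of knots. Further band moves join these in a connected sum. Each move lowers the number of components by one.
\end{proof}

\begin{proposition}\label{prop:sep}
Every knot $K\subset S^3$ satisfies $\Ord(K)\le62\sqrt{c(K)}$.
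\end{proposition}

\begin{proof}
We induct on $n=c(K)$. For $n<18$, use $\Ord(K)\le\op{br}(K)-1\le n$, where the first inequality is from \cite{JMZ}.

Let $n\ge18$, and regard a minimal diagram as a 4-valent planar graph. By the Lipton-Tarjan theorem \cite{LT}, its vertices can be partitioned into sets $P_1,P_2,P_0$ such that no edge joins $P_1$ to $P_2$ and
\[
|P_1|,|P_2|\le2n/3,\qquad |P_0|\le\sqrt{8n}\le2n/3.
\]
Take disjoint regular neighborhoods of the subgraphs spanned by $P_1$ and $P_2$. Their boundary circles meet the diagram once on each edge from $P_1\cup P_2$ to $P_0$, so in at most $4|P_0|$ points.

Each circle has algebraic intersection number zero with the diagram. If it meets the diagram, it therefore contains two adjacent intersection points of opposite signs. A band move along the arc between them removes both, and creates no crossings. After at most $2|P_0|$ moves, the diagram is disjoint from all the circles. The crossings of each connected piece then lie in a single $P_i$, and the link has at most $2|P_0|+1$ components.

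By Lemma \ref{lem:fuse}, at most $4|P_0|$ band moves in total turn $K$ into a connected sum of knots with crossing numbers at most $2n/3$. Lemma \ref{lem:band}, equation \eqref{eq:sum}, and induction give
\[
\Ord(K)\le62\sqrt{2n/3}+4\sqrt{8n}\le62\sqrt n.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:knot}]
The first statement is Proposition \ref{prop:sep}. For the second, apply Proposition \ref{prop:gap} with $w=\Ord(K)+2$.
\end{proof}

\subsection{Knots in a closed 3-manifold}

Fix a closed oriented Riemannian 3-manifold $Y$. In this subsection, $\lesssim$ denotes an inequality up to a constant depending only on $Y$ and its metric. For small $r>0$, we call a smooth knot $K$ \emph{$r$-thick} if its curvature is at most $1/r$, and any two of its points at distance at most $r$ are joined by a subarc of length at most twice their distance. We write $\ell(K)$ for its length, and set
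\[
I_r(K)=\iint_{\{(x,y)\in K\times K\,:\,\dist(x,y)>r\}}\frac{ds_x\,ds_y}{\dist(x,y)^2}.
\]
A \emph{linking form} for $K$ is a closed 1-form $\eta$ on $Y\setminus K$ with integral periods, which near $K$ is the sum of a smooth form and $d\theta/2\pi$, for a positively oriented angular coordinate $\theta$. We can write $\eta=d\Theta$ with $\Theta:Y\setminus K\to\R/\Z$. The closure of a regular level set of $\Theta$ is a Seifert surface $S$, possibly disconnected, whose class depends only on the cohomology class of $\eta$.

For curves in $\R^3$, the number of crossings of a projection, averaged over all directions, is given by the Gauss integral with absolute values \cite{FH}. For unit tangent vectors $T_x,T_y$ its integrand is
\begin{equation}\label{eq:gauss}
\Gamma=\frac{|\det(T_x,T_y,x-y)|}{4\pi|x-y|^3}\le\frac1{4\pi|x-y|^2}.
\end{equation}
On an arc of curvature $\lesssim1/r$ whose chords are comparable to arclength, Taylor expansion gives $\Gamma\lesssim r^{-2}$.

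\begin{proposition}\label{prop:general}
If $K\subset Y$ is $r$-thick and $\eta$ is a linking form for $K$, then
\[
\dep(K,S)\lesssim1+\ell(K)+\|\eta\|_{L^1}+\sqrt{I_r(K)+\ell(K)/r}.
\]
\end{proposition}

\begin{proof}
Put $m=1+\ell(K)+\|\eta\|_{L^1}$ and $E=I_r(K)+\ell(K)/r$. We will use $\lesssim m$ band moves to move $K$ into a ball.

\emph{Step 1: choosing a triangulation.} Fix a smooth triangulation of $Y$. Fix also a smooth family of diffeomorphisms $\psi_u$, parametrized by a closed Euclidean ball, such that $u\mapsto\psi_u(x)$ is a submersion for every $x$. Move the triangulation by $\psi_u$, with $u$ chosen at random. Almost surely $K$ misses the 1-skeleton and meets the faces transversely, in a finite set $Z$.

By the coarea formula, for nonnegative functions $F$ and $G$, the expectation of $\sum_{x\in Z}F(x)$ is $\lesssim\int_KF\,ds$. The expectation of the integral of $G$ over the 1-skeleton is $\lesssim\int_YG$. By Markov's inequality we can therefore choose $u$ so that
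\begin{equation}\label{eq:choice}
|Z|\lesssim m,\qquad\sum_{\text{edges }e}\int_e|\eta|\lesssim m,\qquad
\sum_{x\in Z}\Big(1+\int_{\{y\in K\,:\,\dist(x,y)>r\}}\frac{ds_y}{\dist(x,y)}\Big)\lesssim E.
\end{equation}

\emph{Step 2: band moves.} Choose the level set $S$ to miss the vertices. Then $|S\cdot e|\le1+\int_e|\eta|$ for each edge $e$. Take $|S\cdot e|$ tiny meridian disks of $e$, disjoint from $K$, and orient them so that their union $D$, over all edges, satisfies $(S+D)\cdot e=0$ for every $e$. The split union $K\sqcup\partial D$ is obtained from $K$ by $\lesssim m$ band moves, with induced class $S+D$.

This link meets the faces in $\lesssim m$ points. Its algebraic intersection number with each face is zero, because it bounds $S+D$. In each face, join the positive points to the negative points by disjoint straight segments. After a slight perturbation, a matching of least total length has this property. Band moves along these segments give a link disjoint from the 2-skeleton. It is a split union of links $\mathcal L_\Delta$, one in each tetrahedron $\Delta$.

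The induced class still has intersection number zero with every edge. By Poincar\'e duality, it is the class of a union of Seifert surfaces for the $\mathcal L_\Delta$, each lying in its own tetrahedron.

\emph{Step 3: counting crossings.} Identify $\Delta$ with a regular tetrahedron centered at $0\in\R^3$. Then $\mathcal L_\Delta$ is isotopic to the union of the tangle $\mathcal T=K\cap\Delta$ and of polygonal arcs outside $\Delta$ having $\lesssim m$ segments in total.

Extend each endpoint $x$ of $\mathcal T$ by the radial ray $\{tx:t\ge1\}$. We claim that the extended tangle has $\lesssim E$ crossings on average. Two rays do not cross in a generic projection. By \eqref{eq:gauss} and the estimate following it, $\mathcal T$ has $\lesssim E$ self-crossings on average.

It remains to count crossings of $\mathcal T$ with the ray at $x$. For $y\in\Delta$ and $z$ on this ray we have $|y-z|\gtrsim|y-x|+|x-z|$. So for fixed $y\in\mathcal T$, the integral of $\Gamma$ along the ray is $\lesssim1/|y-x|$. If $\dist(x,y)\le r$, the determinant in \eqref{eq:gauss} is $\lesssim|y-x|^2/r$, since $x$ and $y$ lie on a short arc of $K$. In that case the integral along the ray is $\lesssim1/r$. The claim now follows from \eqref{eq:choice}.

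Choose a generic direction in which the extended tangle has $\lesssim E$ crossings. Shrink $\mathcal T$ towards $0$, keeping it joined to the polygonal arcs by radial segments. Once it is small, its projection misses the polygonal arcs. This gives a diagram of $\mathcal L_\Delta$ with $\lesssim E+m^2$ crossings.

\emph{Step 4: conclusion.} The links $\mathcal L_\Delta$ and their Seifert surfaces lie in a single ball, and there are $\lesssim m$ components. By Lemma \ref{lem:fuse}, a further $\lesssim m$ band moves give a knot $J$ in this ball, which is a connected sum of knots with crossing numbers $\lesssim E+m^2$. Its spread is zero. By \eqref{eq:sum} and Proposition \ref{prop:sep}, its torsion order is $\lesssim\sqrt E+m$. Lemma \ref{lem:band} completes the proof.
\end{proof}

\section{From contact forms to open books}\label{s:openbook}

In this section we fix a contact form $\lambda$, orient $Y$ by $\mu=\lambda\wedge d\lambda$, and fix a number $0<L<\Tm(\lambda)$. We construct fibered knots which follow the Reeb flow and have no orbits of small linking number.

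There are two small parameters. We fix $\ve>0$ first, and then let $\delta\to0$. Constants implied by $O(\cdot)$ depend only on $Y$, its metric, and $\lambda$. Those implied by $O_\ve(\cdot)$ may also depend on $\ve$. The notation $o(\cdot)$ refers to the limit $\delta\to0$ with $\ve$ fixed. We note that $\iota_R\mu=d\lambda$, so that
\begin{equation}\label{eq:mu}
\zeta(R)\,\mu=\zeta\wedge d\lambda\quad\text{for any 1-form }\zeta,\qquad |R|\,\mu=|d\lambda|\,d\mathrm{vol}.
\end{equation}

\subsection{An equidistributed knot}

\begin{lemma}\label{lem:knot}
For small $\delta$ there are a number $N$ comparable to $\ve^{-1}\delta^{-2}$, a number $r=c(\ve)\delta$, and a null-homologous $r$-thick knot $K$, with a parametrization such that:
\begin{enumerate}
\item[(i)] $\dot K=R+O(\ve)$, and the derivatives of $K$ of each fixed order $k$ are $O_\ve(\delta^{1-k})$;
\item[(ii)] the time measure on $K$, divided by $N$, converges weakly to $\mu$ as $\delta\to0$;
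\item[(iii)] the length of $K$ in any ball of radius $\rho\ge r$ is $O_\ve(N\rho^3)$.
\end{enumerate}
We can also keep $K$ at distance at least $r$ from any one given point.
\end{lemma}

\begin{proof}
\emph{Cells.} We first partition $Y$ into measurable sets $Q_1,\dots,Q_n$ of equal measure $v$, comparable to $\delta^3$, such that each $Q_i\cup Q_{i+1}$ has diameter $O(\delta)$. To do so, take the Voronoi cells of a maximal $\delta$-separated set. A walk around a spanning tree of their adjacency graph visits each cell a bounded number of times. Share the measure of each cell equally among its visits, arrange the shares in the order of the walk, and cut the result into $n$ equal parts.

Choose $x_i\in Q_i$. Let $\varphi_t$ be the Reeb flow, and put $\tau=\delta/\ve$ and $N=\tau/v$. Since $\varphi_\tau$ preserves $\mu$, Hall's marriage theorem gives a permutation $\pi$ such that $\varphi_\tau(Q_i)$ meets $Q_{\pi(i)}$ for all $i$. Thus
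\begin{equation}\label{eq:lax}
\dist(\varphi_\tau(x_i),x_{\pi(i)})=O(\delta).
\end{equation}
We will modify $\pi$ twice, preserving \eqref{eq:lax}.

\emph{The homology class.} Let $[\pi]\in H_1(Y;\Z)$ be the class of the sum of the short geodesics from $x_i$ to $x_{\pi(i)}$. Such classes add when we compose permutations with small displacement. For a fixed closed 1-form $\zeta$,
\[
\langle\zeta,[\pi]\rangle=\sum_i\big(\tau\,\zeta(R)(x_i)+O(\delta+\tau^2)\big)
=N\int_Y\zeta\wedge d\lambda+O(\delta^{-2})=O(\delta^{-2}),
\]
provided that $\delta\le\ve^2$. So $[\pi]$ is a combination of finitely many fixed embedded loops, with coefficients $O(\delta^{-2})$.

A tubular neighborhood of such a loop contains a number of parallel copies comparable to $\delta^{-2}$, whose mutual distances exceed a large multiple of $\delta$. Each copy is approximated by a closed chain of distinct points $x_i$ with steps $O(\delta)$, and these chains are disjoint. Shifting cyclically along any chosen set of chains, in either direction, is a permutation with displacement $O(\delta)$. Composing $\pi$ with a bounded number of these permutations, we arrange that $[\pi]=0$.

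\emph{A single cycle.} Consider the pairs $(i,i+1)$ in turn, first for odd $i$ and then for even $i$. Whenever $i$ and $i+1$ lie in different cycles, compose on the left with their transposition. This merges the two cycles and does not change the homology class. In the end there is a single cycle, and each $\pi(i)$ has changed by at most two.

\emph{Embedding.} We now have a closed null-homologous geodesic polygon. Traversing each edge in time $\tau$, its velocity is $R+O(\ve)$ by \eqref{eq:lax}. Move the vertices independently and uniformly at random within balls of radius $\delta$. Each edge can come close to only $O_\ve(1)$ others. The probability that two given nonadjacent edges come within $c\delta$ of each other is $O_\ve(c)$. The same holds for an edge and the given point. By the Lov\'asz local lemma, if $c=c(\ve)$ is small, there is a choice for which none of these events occurs.

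Adjacent edges meet with turning angle $O(\ve)$. Round the corners within distance $c\delta/10$ of the vertices, and take $r$ to be a small multiple of $c\delta$. This gives an $r$-thick knot satisfying (i). Statements (ii) and (iii) hold because each $Q_i$ contributes one edge, of duration $\tau=Nv$, which starts within $O(\delta)$ of $Q_i$.
\end{proof}

\subsection{The linking form}

The knot $K$ is positively transverse to $\xi$. Let $t$ be the parameter on $K$ for which $\lambda(\partial_t)=1$. Choose a symplectic frame of $\xi|_K$ of size $O(1)$, whose derivatives of order $k$ are $O_\ve(\delta^{-k})$. The exponential map then gives tubular coordinates $(t,z)$ for $z\in\R^2$ with $|z|\le r'$. Here $r'$ is a small multiple of $r$, depending on $\ve$. Let $\theta$ be the argument of $z$. Let $\chi(|z|)$ be a cutoff function at scale $r'$, equal to one near $z=0$, and put
\[
\beta=\chi\,\frac{d\theta}{2\pi}.
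\]

\begin{lemma}\label{lem:eta}
For small $\delta$, the knot $K$ has a linking form $\eta=\alpha+\beta$, where $\alpha$ is smooth on $Y$ and $|\alpha-N\lambda|=O(\ve N)$.
\end{lemma}

\begin{proof}
The form $\Omega=-d\beta$ extends smoothly to a Thom form of $K$. It is exact, because $K$ is null-homologous. The forms $\Omega/N$ are $O_\ve(1)$, uniformly in $\delta$. For a fixed smooth 1-form $\zeta$, Lemma \ref{lem:knot} and \eqref{eq:mu} give
\[
\frac1N\int_Y\zeta\wedge\Omega=\frac1N\int_K\zeta+o(1)=\int_Y\zeta\wedge d\lambda+O(\ve)\|\zeta\|_{L^1}+o(1).
\]
Hence every weak-$*$ limit of $\Omega/N$ in $L^\infty$, as $\delta\to0$, is within $O(\ve)$ of $d\lambda$.

Let $P=d^*G$, where $G$ is the Green operator of the Hodge Laplacian. It sends an exact 2-form to a primitive, and it is compact from $L^\infty$ to $C^0$. So $|P(\Omega/N)-P(d\lambda)|=O(\ve)$ for small $\delta$. Thus
\[
\alpha=P(\Omega)+N\big(\lambda-P(d\lambda)\big)
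\]
is a primitive of $\Omega$ with the required estimate. The form $\alpha+\beta$ is closed on $Y\setminus K$ and has period one on the meridian. Since $K$ is null-homologous, we can make all its periods integral by adding to $\alpha$ a closed form on $Y$ of size $O(1)$.
\end{proof}

\subsection{The monodromy}

\begin{proposition}\label{prop:openbook}
For small $\ve$, and for $\delta$ sufficiently small depending on $\ve$, the knot $K$ is fibered, with fiber in the class determined by $\eta$. It has an admissible monodromy whose interior periodic points all have period at least $(1-O(\ve))NL$.
\end{proposition}

\begin{proof}
We modify $\lambda$ near $K$ in three steps. Recall that the Reeb field of $e^f\lambda$ is $e^{-f}(R+W)$, where $W\in\xi$ is determined by $\iota_Wd\lambda=df$ on $\xi$.

\emph{Step 1: making $K$ a Reeb orbit.} Along $K$, the vector $\partial_t-R$ lies in $\xi$ and is $O(\ve)$. Take $f=\chi\cdot\langle p(t),z\rangle$, with $p(t)=O(\ve)$ chosen so that $W=\partial_t-R$ along $K$. Since $p'=O_\ve(\delta^{-1})$, we have $|df|=O(\ve)$ if $r'/\delta$ was chosen small enough. The second derivatives of $f$ are $O_\ve(\delta^{-1})$.

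Let $\lambda_1=e^f\lambda$. Its Reeb field $R_1$ is tangent to $K$, equals $R+O(\ve)$, and has Lipschitz constant $O_\ve(\delta^{-1})$ in the tubular coordinates. It follows that $d\theta(R_1)=O_\ve(\delta^{-1})=o(N)$ in the tube. By Lemma \ref{lem:eta},
\begin{equation}\label{eq:positive}
\eta(R_1)=(1+O(\ve))N\quad\text{on }Y\setminus K.
\end{equation}

\emph{Step 2: a normal form near $K$.} From now on $\ve$ and $\delta$ are fixed, and we work in arbitrarily small neighborhoods of $K$. The forms $\lambda_1$ and $dt+\frac12|z|^2d\theta$ agree along $K$, as do their differentials. The contact neighborhood theorem \cite[\S2.5]{Ge} gives a change of coordinates, tangent to the identity along $K$, after which
\[
\lambda_1=e^u(dt+s\,d\theta),\qquad s=|z|^2/2.
\]
Here $u$ and $du$ vanish along $K$. Thus $u/s$ and $\partial_su$ are bounded. For a Lipschitz vector field tangent to $K$, the old and new angular velocities differ by a quantity which tends to zero at $K$.

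For any $u$, the Reeb field of $e^u(dt+s\,d\theta)$ has angular velocity $-e^{-u}\partial_su$. Choose a cutoff function $\nu(s)$, equal to one near zero, with both its support and $\sup|s\nu'|$ very small. Define $\lambda_2$ by replacing $u$ with $(1-\nu)u$. Its Reeb field $R_2$ is as $C^0$-close to $R_1$ as we like. Its angular velocity is $(1-\nu)$ times that of $R_1$, up to an arbitrarily small error. Thus $R_2=R+O(\ve)$, and \eqref{eq:positive} holds for $R_2$. Near $K$ we have $\lambda_2=dt+s\,d\theta$ and $R_2=\partial_t$.

In this neighborhood, $\eta=\eta_0+dq$ for some function $q$, where
\[
\eta_0=\frac{d\theta}{2\pi}+N'dt,\qquad N'=(1+O(\ve))N.
\]
Subtract $d(\nu_1(s)q)$ from $\eta$, for another cutoff function $\nu_1$. Since $R_2(s)=0$, this replaces $\eta(R_2)$ by a convex combination of $\eta(R_2)$ and $N'$. So we may assume that $\eta=\eta_0$ for $s\le s_1$, where $s_1<1/(2\pi N')$, and that \eqref{eq:positive} still holds for $R_2$.

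\emph{Step 3: the boundary.} Choose $0<s_0<s_1$, and let $X$ be the complement of $\{s<s_0\}$. On the collar $s_0\le s\le s_1$, replace $\lambda_2$ by $a(s)dt+b(s)d\theta$. Here $a$ and $b$ are positive and agree with $1$ and $s$ near $s_1$. We require that $a'\le0$ throughout, that $b'>0$ for $s>s_0$, and that $a'<0$, $b'=0$, $b''>0$ at $s_0$. This defines a contact form $\lambda_3$ on $X$. In the collar its Reeb field $R_3$ is a positive multiple of $b'\partial_t-a'\partial_\theta$.

We have $\eta(R_3)>0$ on $X$, and $R_3$ is tangent to $\partial X$. Hence $\eta$ defines a fibration of $X$ over the circle, transverse to $R_3$. Since $\eta$ has period one on the meridian, a fiber $S$ is connected and has one boundary component, which is a longitude. Let $\phi$ be the return map on $S$ and let $\sigma=\lambda_3|_S$.

Then $d\sigma$ is an area form, and $\phi^*\sigma-\sigma$ is the differential of the return time. Near $\partial S$ we have $\sigma=(a-2\pi N'b)\,dt$. The coefficient is positive and increases strictly towards the boundary. There $\phi$ preserves $s$ and advances $t$ by
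\[
\frac{b'}{N'b'-a'/2\pi}.
\]
This vanishes at $s_0$ and has positive derivative there. So $\phi$ is admissible, after rescaling $\sigma$ by a constant.

\emph{Step 4: periods.} An interior periodic point of $\phi$ corresponds to a closed orbit $\gamma$ of $R_3$, and its period is $\int_\gamma\eta$. The collar is invariant under the flow. If $\gamma$ lies in the collar, it winds at least once in the $t$ direction and nonnegatively in the $\theta$ direction. Thus $\int_\gamma\eta\ge N'\int_K\lambda$. This is at least $N'L$ for small $\delta$, since $\int_K\lambda\to\infty$.

Otherwise $\gamma$ is a closed orbit of $R_2$. We claim that its period exceeds $L$, if $\ve$ is small. If not, there would be vector fields converging uniformly to $R$ with closed orbits of period at most $L$. These periods are bounded below because $R$ is nowhere zero. By the Arzel\`a-Ascoli theorem, $R$ would have a closed orbit of period at most $L$, contrary to the choice of $L$. The estimate \eqref{eq:positive} for $R_2$ now gives $\int_\gamma\eta\ge(1-O(\ve))NL$.
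\end{proof}

\section{Bounds for the shortest orbit}\label{s:proofs}

In this section we prove the remaining results of the introduction. Fix $0<L<\Tm(\lambda)$, and let $K$, $N$, $r$, and $\eta$ be as in Lemmas \ref{lem:knot} and \ref{lem:eta}. Propositions \ref{prop:gap} and \ref{prop:openbook} give
\begin{equation}\label{eq:lower}
(1-O(\ve))\,L\le\liminf_{\delta\to0}\frac{\dep(K,S)}N.
\end{equation}
We also record two bounds on the part of $K\times K$ near the diagonal. By Lemma \ref{lem:knot}(iii), for each $\rho>r$,
\begin{equation}\label{eq:near}
\iint_{r<\dist(x,y)\le\rho}\frac{ds_x\,ds_y}{\dist(x,y)^2}=O_\ve(\rho N^2),
\qquad\frac{\ell(K)}r=O_\ve(N/\delta)=o(N^2).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $f\in C^\infty(Y)$. We apply Proposition \ref{prop:general} to the linking form $\eta-N\,df$, which determines the same class of Seifert surface as $\eta$. We have $\|\beta\|_{L^1}=O(r\,\ell(K))=o(N)$. Lemmas \ref{lem:knot} and \ref{lem:eta}, with \eqref{eq:mu} and \eqref{eq:near}, then give
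\begin{align*}
\limsup_{\delta\to0}\ \ell(K)/N&\le\|d\lambda\|_{L^1}+O(\ve),\\
\limsup_{\delta\to0}\ \|\eta-N\,df\|_{L^1}/N&\le\|\lambda-df\|_{L^1}+O(\ve),\\
\limsup_{\delta\to0}\ I_r(K)/N^2&\le\iint_{Y\times Y}\frac{|d\lambda(x)|\,|d\lambda(y)|}{\dist(x,y)^2}+O(\ve).
\end{align*}
By the Hardy-Littlewood-Sobolev inequality, the double integral is $\lesssim\|d\lambda\|^2_{L^{3/2}}$. Also $\|d\lambda\|_{L^1}\lesssim\|d\lambda\|_{L^{3/2}}$. The constants here and in Proposition \ref{prop:general} do not depend on $\lambda$, $f$, or the orientation of $Y$. Comparing with \eqref{eq:lower} and letting $\ve\to0$, we obtain
\[
L\lesssim\|d\lambda\|_{L^{3/2}}+\|\lambda-df\|_{L^1}.
\]
Now let $L\to\Tm(\lambda)$ and take the infimum over $f$.

If $b_1(Y)=0$, then $\lambda-P(d\lambda)$ is exact. Since $\|P(d\lambda)\|_{L^1}\lesssim\|d\lambda\|_{L^{3/2}}$, the second term is bounded by the first.
\end{proof}

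\begin{proof}[Proof of Theorem \ref{thm:sphere}]
Use the round metric, and keep $K$ at distance at least $r$ from $\infty$. The crossing number $c(K)$ is at most the integral of the Gauss integrand \eqref{eq:gauss} over $K\times K\subset\R^3\times\R^3$.

The density $ds_x\,ds_y/|x-y|^2$ is M\"obius invariant. So with respect to spherical arclength, the integrand is $O(\dist(x,y)^{-2})$. It is continuous away from the diagonal and from $\infty$. On a subarc of $K$ of length at most $2r$, stereographic projection is a similarity up to bounded distortion. Hence the pairs at distance at most $r$ contribute $O(\ell(K)/r)$. By Lemma \ref{lem:knot} and \eqref{eq:near},
\[
\limsup_{\delta\to0}\ c(K)/N^2\le\op{cr}_0(d\lambda)+O(\ve).
\]
In $S^3$ the depth is the torsion order, so Proposition \ref{prop:sep} and \eqref{eq:lower} give
\[
(1-O(\ve))L\le62\sqrt{\op{cr}_0(d\lambda)+O(\ve)}.
\]
Let $\ve\to0$ and $L\to\Tm(\lambda)$. Applying the result to $\Phi^*\lambda$, for all diffeomorphisms $\Phi$, proves the first inequality. The second follows from \eqref{eq:FH}, because $62(\pi/16)^{1/6}<48$.
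\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fluid}]
For (i), apply Theorem \ref{thm:sphere} to $\Phi^*\lambda$. H\"older's inequality gives $\|\cdot\|_{L^{3/2}}\le(2\pi^2)^{1/6}\|\cdot\|_{L^2}$, and $48(2\pi^2)^{1/6}<80$.

For (ii), the 1-form $\lambda$ dual to $u$ satisfies $d\lambda=\kappa*\lambda$. So it is a contact form, its Reeb field is a positive multiple of $u$, and the period of a closed orbit $\gamma$ is $\int_\gamma|u|\,ds$. Since $\lambda$ is coexact, $\lambda=P(d\lambda)$. Both terms in Theorem \ref{thm:main} are therefore $\lesssim\|d\lambda\|_{L^{3/2}}=|\kappa|\,\|u\|_{L^{3/2}}$.
\end{proof}

\end{document}
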